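# The sharp Hartshorne bound for varieties cut out by quadrics, and the secant defect of LQEL manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X\subset\mathbb P^{n+c}$ be a smooth nondegenerate complex variety of dimension $n$, cut out by quadrics. We prove that if $n\ge c+6$, then $X$ is a complete intersection or the Cayley plane. Previous results required $n\ge 2c-1$. We also prove that a manifold with local quadratic entry locus, other than a quadric, has secant defect at most $8$. This answers the question of Lazarsfeld and Van de Ven for that class. The first theorem rests on the Araujo–Castravet formula for the Chern character of the variety of lines through a point.

## 1. Introduction

A *manifold* is a smooth irreducible complex projective variety $X\subset\mathbb P^N$. We write $n$ for its dimension and $c=N-n$ for its codimension. It is *quadratic* if it is a scheme-theoretic intersection of quadrics.

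### Complete intersections

Hartshorne [Ha] conjectured that $X$ is a complete intersection when $n\ge 2c+1$. For quadratic manifolds the previous results are as follows.

- Landsberg [La] proved that $X$ is a complete intersection if $n\ge 3c-2$.
- Ionescu and Russo [IR13] reached Hartshorne's bound $n\ge 2c+1$ and classified the exceptions with $n=2c$.
- Watanabe [Wa] classified the case $n=2c-1$.

These results leave open where the true threshold lies. We determine it. It depends only on the difference $n-c$.

**Theorem A.** *Let $X\subset\mathbb P^{n+c}$ be a nondegenerate quadratic manifold with $n\ge c+6$. Then $X$ is a complete intersection or the Cayley plane $E_6/P_1\subset\mathbb P^{26}$.*

The Cayley plane has $(n,c)=(16,10)$, is quadratic, and is not a complete intersection. So every quadratic manifold with $n\ge c+7$ is a complete intersection, and the constant $7$ is optimal.

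Ionescu and Russo also proved that a quadratic prime Fano manifold of index at least $(2n+5)/3$ is a complete intersection [IR13, Theorem 3.8(5)]. Theorem A lowers the slope from $2/3$ to $1/2$.

**Corollary B.** *Let $X$ be a quadratic manifold whose Picard group is generated by the hyperplane class $h$. Suppose $-K_X=ih$ with $i\ge (n+9)/2$. Then $X$ is a complete intersection or is isomorphic to $E_7/P_7$, which has $(n,i)=(27,18)$.*

### Secant defect

Let $SX$ be the secant variety of $X$, and let $\delta=2n+1-\dim SX$ be the secant defect. Lazarsfeld and Van de Ven [LV] asked how large $\delta$ can be when $SX\ne\mathbb P^N$. No example with $\delta>8$ is known.

A nondegenerate manifold $X\subsetneq\mathbb P^N$ with $\delta>0$ is *LQEL* (local quadratic entry locus) if two general points of $X$ lie on a $\delta$-dimensional quadric contained in $X$. This class includes the Severi varieties and all secant defective manifolds with Green's property $N_2$ [Ru, §1].

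For LQEL manifolds other than quadrics, Russo [Ru] proved that $2^{\lfloor(\delta-1)/2\rfloor}$ divides $n-\delta$; see also [Na]. This gives a bound on $\delta$ that is logarithmic in $n$ [Fu]. The bound $\delta\le 8$ is predicted by a conjecture of Ionescu and Russo ([IR08, Remark 3.8], [IR14, §4]). To my knowledge, no bound independent of $n$ was known.

**Theorem C.** *Let $X$ be an LQEL manifold that is not a quadric. Then $\delta\le 8$. If $\delta=7$, then $n=15$. If $\delta=8$, then $X$ is the Cayley plane in $\mathbb P^{26}$ or its isomorphic projection to $\mathbb P^{25}$.*

We make no claim about Hartshorne's conjecture or the Lazarsfeld–Van de Ven question for arbitrary manifolds.

### Method

Araujo and Castravet [AC] express the Chern character of a minimal family $Y$ of rational curves through a point in terms of that of $X$. A condition on $\operatorname{ch}_{k+1}$ of $X$ thereby becomes a condition on $\operatorname{ch}_k$ of $Y$.

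We show that the singular loci of the quadrics containing $X$ cut out on $X$ a family of complete intersections (§5). By Barth's theorem, the variation of this family forces a linear relation among $\operatorname{ch}_1,\operatorname{ch}_2,\operatorname{ch}_3$ of the normal bundle (§3). The Araujo–Castravet formula turns this relation into the equality case of a Bogomolov-type inequality on $Y$. That forces $Y$, and then $X$, to be a complete intersection (§6).

Fedorov [Fe] recently combined the Barth–Larsen theorem, a Chern character comparison on the conormal variety, and the formula of [AC] to classify manifolds with smooth dual. Proposition 2 below is a comparison of the same kind, for fibrations by intersections of quadrics.

## 2. Notation and known facts

The space $\mathbb P(V)=\mathbb P^N$ parametrizes lines in $V$, and projective bundles follow the same convention. Cohomology has rational coefficients. On any embedded manifold, $h$ is the hyperplane class and $t=e^h$.

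We write $\alpha\equiv_m\beta$ if the components of $\alpha$ and $\beta$ in $H^{2j}$ agree for all $j<m$. For $m\le n$, a polynomial $R$ satisfies $R(t)\equiv_m0$ exactly when it is divisible by $(t-1)^m$. We say that $X$ satisfies $(H_m)$ if $H^{2j}(X)=\mathbb Qh^j$ for all $j\le m$.

Let $\hat T\subset V\otimes\mathcal O_X$ be the bundle of tangent spaces to the affine cone over $X$. Put
$$E_X=\mathcal N_{X/\mathbb P^N}^\vee(2)\subset V^\vee\otimes\mathcal O_X(1).$$
Then $(V\otimes\mathcal O_X)/\hat T=E_X^\vee(1)$, and
$$\operatorname{ch}T_X=t\operatorname{ch}\hat T-1,\qquad \operatorname{ch}\hat T=N+1-t\operatorname{ch}E_X^\vee, \tag{1}$$
$$K_X+c_1(E_X)=-(n-c+1)h. \tag{2}$$

Let $U=H^0(\mathcal I_X(2))$, viewed as a space of symmetric bilinear forms on $V$. If $X$ is quadratic, the map $q\mapsto q(x,\cdot)$ is a surjection $U\otimes\mathcal O_X\to E_X$.

We use the following facts.

**(F1)** By Barth's theorem [Ba], $H^j(\mathbb P^N)\to H^j(X)$ is an isomorphism for $j\le 2n-N$. Since $X$ projects isomorphically into $\mathbb P^{2n+1-\delta}$, condition $(H_m)$ holds if $\delta\ge 2m+1$.

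**(F2)** If $X$ is the common zero set of $u\le N-9$ forms, then $(H_4)$ holds. Indeed, $\mathbb P^N\setminus X$ is covered by $u$ affine open sets. By Andreotti–Frankel and Mayer–Vietoris, its cohomology vanishes in degrees $\ge N+u$. By duality, $H^j(\mathbb P^N,X)=0$ for $j\le 9$.

**(F3)** If $n\ge1$ and $c$ forms vanishing on $X$ generate its conormal bundle, then $X$ is their complete intersection. Indeed, $X$ is an open and closed subscheme of their zero scheme, which is connected because $c<N$.

**(F4)** A torsion-free sheaf $Q$ of degree $0$ that is generated by a space of sections is free, with a basis in that space. To see this, choose sections giving an inclusion $\mathcal O^k\subset Q$ with torsion cokernel. The cokernel is supported in codimension $\ge2$, so $Q\subset Q^{\vee\vee}=\mathcal O^k$. In particular, by (F3), a positive-dimensional quadratic manifold with $c_1(E_X)=0$ is a complete intersection of quadrics.

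**(F5)** [IR13, Theorems 2.4 and 3.8] Let $X$ be nondegenerate and quadratic. Let $Y\subset\mathbb P^{n-1}$ be the scheme of lines in $X$ through a general point. If $Y$ is nonempty, it is smooth and is cut out scheme-theoretically by at most $c$ quadrics. It is nonempty if $n\ge c+1$. If $n\ge 2c+1$, then $X$ is a complete intersection.

**(F6)** [AC, Proposition 1.1 and Lemma 2.7] Let $Y\subset\mathbb P^{n-1}$ be an irreducible component of the scheme of lines through a general point of a manifold $X$. Let $L$ be its hyperplane class. Let $\Theta:H^{2k}(X)\to H^{2k-2}(Y)$ be pull-back to the universal line followed by push-forward. Then $\Theta(h^k)=L^{k-1}$ for $k\geq1$, and
$$\operatorname{ch}T_Y=\frac{L}{1-e^{-L}}\,\Theta(\operatorname{ch}T_X)-e^L-1.$$
In degree $0$ this is the usual formula $\dim Y=-K_X\cdot(\text{line})-2$.

## 3. Fibrations by intersections of quadrics

Let $A$ be a vector space and $G\subset A\otimes\mathcal O_X$ a nonzero subbundle. Consider
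$$\psi:\mathbb P(G)\subset X\times\mathbb P(A)\longrightarrow\mathbb P(A).$$
Let $D$ be its image, and assume $\dim D\ge1$. We regard the fibres of $\psi$ as subschemes of $X$. The fibre over a general point of $D$ is smooth of pure dimension $f=\dim\mathbb P(G)-\dim D$. Assume $f\ge1$.

Let $\Lambda\subset\mathbb P(A)$ be a general linear subspace of codimension $\dim D-1$. By Bertini's theorems, $W=\psi^{-1}(\Lambda)$ is smooth and irreducible of dimension $f+1$. Take the Stein factorization
$$W\xrightarrow{\ \pi\ }B\xrightarrow{\ a\ }D\cap\Lambda .$$
Then $B$ is a smooth projective curve, $\pi$ is flat, and $W$ embeds in $X\times B$. Since $W$ is irreducible,
$$\dim\psi^{-1}(a(b))=f\quad\text{for every }b\in B. \tag{3}$$
The linear spans of the general fibres of $\pi$ extend to a subbundle $\mathcal K\subset V\otimes\mathcal O_B$, and $W\subset\mathbb P(\mathcal K)$.

We say that $\psi$ has *type $r$* if $\operatorname{rk}\mathcal K=f+r+1$ and $W$ is the zero scheme in $\mathbb P(\mathcal K)$ of a rank $r$ subbundle $\mathcal I\subset S^2\mathcal K^\vee$.

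**Lemma 1.**

(a) *If the components of a general fibre of $\psi$ are smooth quadrics, then $\psi$ has type $1$.*

(b) *Let $X$ be quadratic. Suppose a bilinear map $\beta:A\times V\to A'$ induces a map $A\otimes\mathcal O_X\to A'\otimes\mathcal O_X(1)$ of constant rank with kernel $G$. Put $K_a=\ker\beta(a,\cdot)$. Then $\psi^{-1}(a)=X\cap\mathbb P(K_a)$ as schemes. If a general fibre is a complete intersection of $r$ quadrics in its span, then $\psi$ has type $r$.*

*Proof.* (a) Here $W$ is a prime divisor of relative degree $2$ in the smooth variety $\mathbb P(\mathcal K)$, and it contains no fibre of $\mathbb P(\mathcal K)\to B$.

(b) Because the rank is constant, $\mathbb P(G)$ is the zero scheme of $\beta$ on $X\times\mathbb P(A)$. This gives the first assertion.

The inclusion $\mathcal K_b\subset K_{a(b)}$ holds for general $b$, hence for all $b$. By (3), $X\cap\mathbb P(\mathcal K_b)$ therefore has dimension at most $f$ in $\mathbb P(\mathcal K_b)=\mathbb P^{f+r}$. So the restriction map $U\to S^2\mathcal K_b^\vee$ has rank at least $r$ for every $b$. Its rank is at most $r$ for general $b$. It thus has constant rank $r$, and its image is a subbundle $\mathcal I$.

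All fibres of the zero scheme $W'$ of $\mathcal I$ are complete intersections of dimension $f$, so $W'$ is flat over $B$. The flat subschemes $W\subset W'$ agree over a dense open subset of $B$. Hence $W=W'$. ∎

Let $\xi=c_1(a^*\mathcal O(1))\in H^2(B)$, a nonzero class. When $\psi$ has type $r$, define rational numbers $\alpha_0,\alpha_1,\alpha_2$ by
$$c_1(T_B)=(\alpha_0-\dim D+1)\,\xi,\qquad c_1(\mathcal K)=\alpha_1\xi,\qquad c_1(\mathcal I)=\alpha_2\xi .$$

**Proposition 2.** *Suppose that $\psi$ has type $r$, and that $X$ satisfies $(H_m)$ for some $m\le f$. Then*
$$\operatorname{ch}T_X+\operatorname{ch}G\equiv_m\dim D+(f+r+1)t-rt^2, \tag{4}$$
$$\operatorname{ch}G\equiv_m\alpha_0+\alpha_1t+\alpha_2t^2. \tag{5}$$
*In particular, if $G=\hat T$, then $(t-1)^m$ divides the polynomial*
$$R(t)=(1+t)(\alpha_0+\alpha_1t+\alpha_2t^2)-(\dim D+1)-(f+r+1)t+rt^2. \tag{6}$$

*Proof.* We compute $\operatorname{ch}T_W$ in two ways, using $\xi^2=0$. The normal bundle of $W$ in $\mathbb P(G)$ is a sum of $\dim D-1$ copies of $\psi^*\mathcal O(1)$. The relative Euler sequence therefore gives
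$$\operatorname{ch}T_W=\operatorname{ch}T_X+(1+\xi)\operatorname{ch}G-1-(\dim D-1)(1+\xi).$$
The normal bundle of $W$ in $\mathbb P(\mathcal K)$ is $\pi^*\mathcal I^\vee\otimes\mathcal O(2h)$, so
$$\operatorname{ch}T_W=c_1(T_B)+(f+r+1+\alpha_1\xi)\,t-(r-\alpha_2\xi)\,t^2 .$$
Subtracting gives the following identity on $W$:
$$\bigl[\operatorname{ch}T_X+\operatorname{ch}G-\dim D-(f+r+1)t+rt^2\bigr]+\xi\bigl[\operatorname{ch}G-\alpha_0-\alpha_1t-\alpha_2t^2\bigr]=0 .$$

Both brackets are pulled back from $X$. By $(H_m)$, their components in $H^{2j}(X)$ for $j\le m$ have the form $u_jh^j$ and $v_jh^j$, with $u_j,v_j\in\mathbb Q$. Thus $u_0=0$, and on $W$
$$u_jh^j+v_{j-1}\,\xi h^{j-1}=0\qquad(1\le j\le m).$$
Restricting to a general fibre of $\pi$ gives $u_j=0$, since $j\le f$. Then $v_{j-1}=0$, since $\int_W\xi h^f>0$. This proves (4) and (5).

The last assertion follows from (1), which gives $\operatorname{ch}T_X+\operatorname{ch}\hat T=(1+t)\operatorname{ch}\hat T-1$. ∎

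## 4. Proof of Theorem C

Let $X$ be an LQEL manifold with $\delta\ge7$ that is not a quadric, so that $n>\delta$. We apply §3 to $G=\hat T\subset V\otimes\mathcal O_X$. The image of $\psi$ is the tangent variety of $X$, which lies in $SX$. The fibre $\psi^{-1}(p)$ is the subscheme of $X$ defined by the derivatives $\partial_pF$, where $F$ runs over the forms vanishing on $X$.

**Step 1: $\psi$ has type $1$** (compare [IR17, Proposition 4.1]). A general $p\in SX$ lies in the span of a $\delta$-dimensional quadric $Q\subset X$, and $p\notin X$. The polar section $Q\cap p^\perp$ is a subscheme of $\psi^{-1}(p)$. Hence $D=SX$ and $f=\delta-1$.

The fibre $\psi^{-1}(p)$ is smooth of pure dimension $\delta-1$, so $Q\cap p^\perp$ is one of its components and is smooth. Since $p\notin Q$, the quadric $Q$ is smooth too.

Let $\mathbb P(\hat T)\to S\to SX$ be the Stein factorization of $\psi$. The points of $S$ whose fibre has the form $Q\cap p^\perp$ make up a constructible set dominating $SX$. As $S$ is irreducible and finite over $SX$, this set contains a dense open subset of $S$. So every component of a general fibre of $\psi$ has this form, and Lemma 1(a) applies.

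**Step 2: $\delta\le8$.** Substituting $\dim D=2n+1-\delta$, $f=\delta-1$ and $r=1$ in (6) gives
$$R(-1)=-2(n-\delta)\ne0 .$$
If $\delta\ge9$, then $(H_4)$ holds by (F1). By Proposition 2, the nonzero polynomial $R$, of degree at most $3$, would be divisible by $(t-1)^4$. This is impossible, so $\delta\le8$.

For $\delta\in\{7,8\}$, condition $(H_3)$ holds, so $R=\alpha_2(t-1)^3$. Evaluating at $-1$ gives $n-\delta=4\alpha_2$.

**Step 3: $\alpha_2=2$.** Put $\mathcal L=a^*\mathcal O(-1)\subset V\otimes\mathcal O_B$. Since $X$ has codimension at least $2$ in $SX$, we have $a(b)\notin X$ for all $b$.

Pull $\mathcal K,\mathcal I,\mathcal L$ back to a finite cover of $B$ over which the quadrics $Q$ of Step 1 can be chosen algebraically. This does not change $\alpha_2$. By properness, these quadrics extend to a family $Q_b\subset\mathbb P(\mathcal F_b)$. Here $\mathcal F\subset V\otimes\mathcal O$ is a subbundle of rank $\delta+2$, and the family is defined by a line subbundle $\mathcal J\subset S^2\mathcal F^\vee$.

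By continuity, each $Q_b$ is a subscheme of $X$, and $\mathcal L$ and $\mathcal K$ are orthogonal subbundles of $\mathcal F$. Since $a(b)\notin Q_b$, we have $\mathcal F=\mathcal L\oplus\mathcal K$, and restriction to $\mathcal L$ gives $\mathcal J\cong\mathcal L^{-2}$.

Restriction to $\mathcal K$ gives a map $\mathcal J\to\mathcal I$. Suppose it vanishes at $b$. Then $Q_b$ is the double of the hyperplane $\mathbb P(\mathcal K_b)$. The tangent space of $X$ at every point of this hyperplane then contains $a(b)$. So $\dim\psi^{-1}(a(b))\ge\delta$, contrary to (3). Hence $\mathcal I\cong\mathcal L^{-2}$, which means $\alpha_2=2$.

We conclude that $n=\delta+8$. Finally, by [IR17, Proposition 5.3(ix)], the only non-quadric LQEL manifolds with $\delta=(n+8)/3$ are the spinor tenfold, the Cayley plane, and the isomorphic projection of the Cayley plane to $\mathbb P^{25}$. This settles the case $(n,\delta)=(16,8)$. ∎

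## 5. Singular loci of the quadrics containing $X$

**Proposition 3.** *Let $X$ be a nondegenerate quadratic manifold with $n>c$ and $\dim U>c$. Put $G=\ker(U\otimes\mathcal O_X\to E_X)$. Let $r$ be the codimension of the image $D$ of $\psi:\mathbb P(G)\to\mathbb P(U)$. Then $\dim D\ge1$, $f=n-c+r$, and $\psi$ has type $r$.*

*Proof.* The map $U\otimes\mathcal O_X\to V^\vee\otimes\mathcal O_X(1)$ has constant rank $c$. As in Lemma 1(b), the fibre of $\psi$ over $q$ is the scheme $X\cap\mathbb P(\ker q)$. If $D$ were a single point $q$, then $X$ would lie in $\mathbb P(\ker q)$, contrary to nondegeneracy. Counting dimensions gives $f=n-c+r$.

Let $q\in D$ be general, let $K=\ker q$, and let $F=X\cap\mathbb P(K)$. Then $F$ is smooth of pure dimension $f$. Let $s$ be its codimension in $\mathbb P(K)$, and form $E_F$ with respect to $\mathbb P(K)$. We show that $s=r$.

*Proof that $s\ge r$.* The normal bundle of $F$ in $\mathbb P(G)$ is trivial, and so is $\psi^*\mathcal O(1)|_F$. By adjunction and (2),
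$$K_F=(K_X-c_1(G))|_F=(K_X+c_1(E_X))|_F=-(n-c+1)h .$$
Applying (2) to $F\subset\mathbb P(K)$ now gives
$$c_1(E_F)=-(f-s+1)h+(n-c+1)h=(s-r)h .$$
Since $F$ is cut out by quadrics, $E_F$ is globally generated. Hence $s\ge r$.

*Proof that $s\le r$.* Let $x\in F$. Let $x(\epsilon)$ be an arc in the affine cone over $X$ that starts at a vector representing $x$. Differentiate $q(x(\epsilon),x(\epsilon))=0$ twice and use $q(x,\cdot)=0$. This gives $q(x'(0),x'(0))=0$, so $\hat T_x$ is isotropic for $q$.

Because $F$ is the scheme-theoretic intersection and is smooth, $\dim(\hat T_x\cap K)=f+1$. The image of $\hat T_x$ in $V/K$ is therefore an isotropic subspace of dimension $n-f=c-r$. The form $q$ is nondegenerate on $V/K$, and
$$\dim V/K=(n+c+1)-(f+s+1)=2c-r-s .$$
Hence $2(c-r)\le 2c-r-s$, that is, $s\le r$.

Since $f\ge r=s$, any two components of $F$ meet in $\mathbb P(K)$. As $F$ is smooth, it is irreducible. Also $c_1(E_F)=0$. By (F4), $F$ is a complete intersection of $r$ quadrics in $\mathbb P(K)$, and Lemma 1(b) applies. ∎

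## 6. Passing to the variety of lines

**Lemma 4.** *Let $Z\subset\mathbb P^M$ be a quadratic manifold, possibly degenerate, of dimension $d\ge2$. Suppose that $2\operatorname{ch}_2(E_Z)=c_1(E_Z)\,h$. Then $Z$ is a complete intersection of hyperplanes and quadrics.*

*Proof.* Let $Q_i$ be the quotients of the Harder–Narasimhan filtration of $E=E_Z$ with respect to $h$. Let $r_i$ be their ranks, and put
$$\mu_i=\frac{c_1(Q_i)h^{d-1}}{r_i\deg Z}.$$
Since $E$ is globally generated and is a subbundle of $\mathcal O(1)^{M+1}$, we have $0\le\mu_i\le1$.

Bogomolov's inequality [HL, Theorem 7.3.1] and the Hodge index theorem give
$$2\operatorname{ch}_2(Q_i)h^{d-2}\le\frac{c_1(Q_i)^2h^{d-2}}{r_i}\le r_i\mu_i^2\deg Z .$$
Summing over $i$ and using the hypothesis, we get $\sum r_i\mu_i\le\sum r_i\mu_i^2$. So every $\mu_i$ is $0$ or $1$. There is thus an exact sequence
$$0\to E'\to E\to E''\to0$$
in which $E''$ is torsion-free of degree $0$ and $E'(-1)$ has degree $0$. Either term may vanish.

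By (F4), $E''$ is free, with a basis given by quadrics containing $Z$. Therefore $E'$ is a subbundle, and $E'^\vee(1)$ is a quotient of the globally generated bundle $E^\vee(1)$. By (F4) again, $E'(-1)$ is free.

A global section of $E(-1)=\hat T^\perp$ is a linear form vanishing on $Z$. We have thus found $\operatorname{rk}E$ linear and quadratic forms that generate the conormal bundle of $Z$. The lemma follows from (F3). ∎

**Theorem 5.** *A nondegenerate quadratic manifold with $n\ge c+4$ that satisfies $(H_4)$ is a complete intersection.*

*Proof.* If $\dim U=c$ there is nothing to prove. Otherwise Proposition 3 applies, and $f\ge4$. Since $\operatorname{ch}E_X=\dim U-\operatorname{ch}G$, formula (5) gives rational numbers $\beta_i$ with
$$\operatorname{ch}E_X\equiv_4\beta_0+\beta_1t+\beta_2t^2,\qquad\beta_0+\beta_1+\beta_2=c. \tag{7}$$
By (1),
$$\operatorname{ch}T_X\equiv_4 n+(N+1-\beta_1)(t-1)-\beta_0(t^2-1).$$

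Let $Y\subset\mathbb P^{n-1}$ be as in (F5). It is smooth and is cut out by $c\le n-4$ quadrics, so it is connected. Hence it is a quadratic manifold of dimension $d\ge n-1-c\ge3$.

We have $\Theta(t^k)=(e^{kL}-1)/L$. The Araujo–Castravet formula (F6) therefore gives
$$\begin{aligned}\operatorname{ch}T_Y&\equiv_3(N+1-\beta_1)e^L-\beta_0(e^{2L}+e^L)-e^L-1\\&=(n+\beta_2)e^L-\beta_0e^{2L}-1 .\end{aligned}$$
The normal bundle of $Y$ has Chern character $ne^L-1-\operatorname{ch}T_Y\equiv_3\beta_0e^{2L}-\beta_2e^L$. Consequently
$$\operatorname{ch}E_Y\equiv_3\beta_0-\beta_2e^L .$$
In particular $2\operatorname{ch}_2(E_Y)=c_1(E_Y)L$. By Lemma 4, $Y$ is a complete intersection of $\mu$ hyperplanes and $k$ quadrics, for some $\mu,k\ge0$. So $E_Y\cong\mathcal O(1)^\mu\oplus\mathcal O^k$ and $\mu=-\beta_2$.

Since $c$ quadrics cut out $Y$, there is a surjection $\mathcal O_Y^c\to E_Y$. Its kernel has rank $c-(n-1-d)<d$ and total Chern class $(1+L)^{-\mu}$. The $d$-th Chern class $\binom{-\mu}{d}L^d$ must therefore vanish, which forces $\mu=0$.

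Thus $\beta_2=0$, and (7) gives $2\operatorname{ch}_2(E_X)=\beta_1h^2=c_1(E_X)h$. By Lemma 4, $X$ is a complete intersection. ∎

## 7. Proofs of Theorem A and Corollary B

*Proof of Theorem A.* Suppose that $n\ge c+6$ and that $X$ is not a complete intersection. By Theorem 5, $(H_4)$ fails. Then (F1) gives $\delta\le8$, and (F2) gives:
$$X\text{ is not the common zero set of }N-9\text{ or fewer forms.} \tag{8}$$
Since $\delta=n-c+1+\operatorname{codim}SX$, there are two cases. In both, $\delta\ge7$, so $(H_3)$ holds.

**Case 1: $SX=\mathbb P^N$.** By Fulton and Hansen [FH], the tangent and secant varieties of a manifold with $\delta>0$ coincide. So $\psi:\mathbb P(\hat T)\to\mathbb P^N$ is surjective, with $f=n-c\ge6$.

The bundle $\hat T$ is the kernel of the constant rank map $V\otimes\mathcal O_X\to U^\vee\otimes\mathcal O_X(1)$. Hence
$$\psi^{-1}(p)=X\cap\mathbb P(K_p),\qquad K_p=\{v\in V: q(p,v)=0\text{ for all }q\in U\}.$$

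Consider the map $V\to U^\vee$ sending $v$ to the functional $q\mapsto q(v,v)$. Its differential at $p$ has kernel $K_p$. So the closure of its image is a cone of dimension $u=N+1-\dim K_p$, for general $p$. On this cone, $u$ general linear forms vanish simultaneously only at $0$. Hence $X$ is the common zero set of $u$ quadrics, and (8) gives $\dim K_p\le9$.

A general fibre of $\psi$ is therefore smooth of pure dimension at least $6$, lies in a $\mathbb P^8$, and is cut out by quadrics. It is thus irreducible, of codimension $r\le2$ in its span. By (F5), it is a complete intersection of $r$ quadrics there. By Lemma 1(b), $\psi$ has type $r$.

Since the general fibre is connected, $B$ is a line in $\mathbb P^N$. So $\alpha_0=N+1$, and (6) gives $R(0)=0$. Proposition 2 with $m=3$ gives $R=\alpha_2(t-1)^3$, so $\alpha_2=0$.

Now (5) reads $\operatorname{ch}\hat T\equiv_3N+1+\alpha_1t$. By (1), $\operatorname{ch}E_X^\vee\equiv_3-\alpha_1$, so $c_1(E_X)=0$. By (F4), $X$ is a complete intersection, a contradiction.

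**Case 2: $SX$ is a hypersurface, $n=c+6$ and $\delta=8$.** Let $\varphi:SX\setminus X\to\mathbb P(U^\vee)$ be the morphism given by the quadrics of $U$.

Suppose its general fibre has dimension at least $10$. Then its image has dimension at most $N-11$, so $N-10$ general quadrics of $U$ cut out $X$ on $SX$ as a set. Adding the equation of $SX$ contradicts (8). So the general fibre has dimension at most $9$.

Let $x,y\in X$ be general, and let $p$ be a general point of the line joining them. The pairs of distinct points of $X$ collinear with $p$ form a set of dimension at least $\delta=8$ at $(x,y)$. Each line through $p$ meets $X$ in a finite set. So the corresponding secant lines sweep out an irreducible cone $C\subset SX$ with vertex $p$, of dimension at least $9$, that contains $x$ and $y$.

The quadrics of $U$ have proportional restrictions to any secant line. Hence $\varphi$ is constant on $C\setminus X$. By generic smoothness, the fibre of $\varphi$ through $p$ is smooth at $p$, of dimension at most $9$. It therefore coincides with $C$ near $p$.

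A cone that is smooth at its vertex is linear, so $C=\mathbb P^9$. As $\varphi$ is constant on $C\setminus X$, the restriction of $U$ to $C$ is one-dimensional. Hence $X\cap C$ is an $8$-dimensional quadric through $x$ and $y$.

Thus $X$ is LQEL with $\delta=8$. By Theorem C, $n=16$. Then $N=2n-6=26$, and $X$ is the Cayley plane. ∎

*Proof of Corollary B.* We may assume that $X$ is nondegenerate and not linear. Since $i\ge(n+3)/2$, results of Mori and Hwang show that the variety $Y\subset\mathbb P^{n-1}$ of lines through a general point is a nondegenerate manifold of dimension $i-2$; see [IR13, Examples 2.1 and Theorem 2.2]. It is quadratic by (F5), and
$$\dim Y-\operatorname{codim}Y=2i-n-3\ge6 .$$
By Theorem A, $Y$ is a complete intersection or the Cayley plane.

In the first case we use [IR13, Theorem 2.4(4)]: if $\operatorname{Pic}X=\mathbb Zh$, $\dim Y\ge(n-1)/2$ and $Y$ is a complete intersection, then $n\ge2c+1$. By (F5), $X$ is a complete intersection.

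In the second case, $Y$ is the variety of minimal rational tangents of $E_7/P_7$. By Mok's theorem [Mo], an irreducible compact Hermitian symmetric space is determined, among Fano manifolds of Picard number one, by its variety of minimal rational tangents at a general point. Hence $X\cong E_7/P_7$. ∎

## References

Statement numbers in [AC], [IR08], [IR13], [IR14] and [IR17] refer to the arXiv versions.

[AC] C. Araujo, A.-M. Castravet, *Polarized minimal families of rational curves and higher Fano manifolds*, Amer. J. Math. 134 (2012).

[Ba] W. Barth, *Transplanting cohomology classes in complex-projective space*, Amer. J. Math. 92 (1970).

[Fe] T. Fedorov, *On smooth projective varieties with positive duality defect* (also titled *On dual varieties of smooth projective varieties*), arXiv:2611.34498.

[FH] W. Fulton, J. Hansen, *A connectedness theorem for projective varieties, with applications to intersections and singularities of mappings*, Ann. of Math. 110 (1979).

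[Fu] B. Fu, *Inductive characterizations of hyperquadrics*, Math. Ann. 340 (2008).

[Ha] R. Hartshorne, *Varieties of small codimension in projective space*, Bull. Amer. Math. Soc. 80 (1974).

[HL] D. Huybrechts, M. Lehn, *The Geometry of Moduli Spaces of Sheaves*, 2nd ed., Cambridge University Press, 2010.

[IR08] P. Ionescu, F. Russo, *Varieties with quadratic entry locus, II*, Compos. Math. 144 (2008); arXiv:math/0703531.

[IR13] P. Ionescu, F. Russo, *Manifolds covered by lines and the Hartshorne Conjecture for quadratic manifolds*, Amer. J. Math. 135 (2013); arXiv:1209.2047.

[IR14] P. Ionescu, F. Russo, *On dual defective manifolds*, Math. Res. Lett. 21 (2014); arXiv:1209.2049.

[IR17] P. Ionescu, F. Russo, *Remarks on defective Fano manifolds*, Ann. Univ. Ferrara 63 (2017); arXiv:1702.00625.

[La] J. M. Landsberg, *Differential-geometric characterizations of complete intersections*, J. Differential Geom. 44 (1996).

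[LV] R. Lazarsfeld, A. Van de Ven, *Topics in the Geometry of Projective Space*, DMV Seminar 4, Birkhäuser, 1984.

[Mo] N. Mok, *Recognizing certain rational homogeneous manifolds of Picard number 1 from their varieties of minimal rational tangents*, AMS/IP Stud. Adv. Math. 42 (2008).

[Na] O. Nash, *K-theory, LQEL manifolds and Severi varieties*, Geom. Topol. 18 (2014).

[Ru] F. Russo, *Varieties with quadratic entry locus, I*, Math. Ann. 344 (2009); arXiv:math/0701889.

[Wa] K. Watanabe, *Quadratic varieties of small codimension*, arXiv:2405.04002.
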